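\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{definition}{Definition}
\newenvironment{proof}{\smallskip \noindent{\bf Proof}:}{\hfill\rule{2mm}{3mm}\smallskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ann}{\mathcal{A}}
\newcommand{\vare}{\varepsilon}
\begin{document}
\title{On anomalous dissipation for 2D incompressible flow with Navier friction condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The inviscid limit of the 2D Navier-Stokes equations with Navier friction condition was treated in \cite{LNP} for initial vorticities in $L^p$, $p>2$, and it is now known that no energy is lost in this limit when $p>1$. We show that anomalous dissipation does occur when only the kinetic energy is controlled. In any smooth bounded domain we construct smooth solutions whose initial velocities converge strongly in $L^2$, whose body forces tend to zero in $L^\infty((0,T);L^2)$, and in which viscosity dissipates, in the limit, all but an arbitrarily small fraction of the initial energy. The same holds with the no-slip condition, on the torus and in the plane.
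\end{abstract}

\section{Introduction}

Clopeau, Mikeli\'c and Robert \cite{CMR} showed that planar viscous flows with Navier friction condition converge to solutions of the Euler equations when the initial vorticity is bounded. Lopes Filho, Nussenzveig Lopes and Planas \cite{LNP} reached initial vorticities in $L^p$, $p>2$. They asked how rough the data may be, and whether the limit conserves the $L^p$ norm of vorticity. Demmel \cite{Demmel} has recently lowered the exponent to $p>1$ and answered the second question affirmatively. He also proved that, in this range, the viscous dissipation of energy vanishes with the viscosity; see \cite{DW} for related results. The present article concerns the end of this scale of spaces, where nothing but the kinetic energy is controlled. We prove that there the dissipation need not vanish.

The persistence of dissipation as $\nu\to0$, known as anomalous dissipation, is a basic hypothesis in the theory of three-dimensional turbulence. Rigorous examples for the forced three-dimensional equations were given by Bru\`e and De Lellis \cite{BDL}; see also \cite{Cheskidov}. In two dimensions vorticity is not stretched, and the phenomenon is not expected away from walls. One can of course produce it by placing energy directly at the viscous length scale, as in the shear flow $(e^{-t}\sin(x_2/\sqrt\nu),0)$. The problem is therefore posed for initial velocities which converge strongly in $L^2$, and for forces which converge strongly in $L^2$ of space and time.

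In that setting the known results exclude anomalous dissipation under some further assumption. On the torus it is enough that the initial vorticities be bounded in $L^p$ for some $p>1$ \cite{CLNS}, or that they be vortex sheets of distinguished sign, as in Delort's theorem \cite{DRP,ELN}. It is also enough that the velocities converge strongly \cite{LMP,JLLN}. We refer to \cite{DRM} for the structure of the limiting dissipation, and to \cite{BLN} for a conditional interior result with no-slip walls. To our knowledge it has remained open whether any further assumption is needed.

We show that one is needed, even when the limiting force is zero. Given $T>0$ and $\vare\in(0,1)$, Theorem \ref{main} provides a field $u_0\neq0$ and smooth solutions $u^\nu$, with forces $f^\nu$, such that
\[
\|u^\nu(0)-u_0\|_{L^2}\to0,\qquad \sup_{0\le t\le T}\|f^\nu(t)\|_{L^2}\to0,
\]
and
\[
\lim_{\nu\to0}\ \nu\int_0^T\|\nabla u^\nu\|_{L^2}^2\,dt\ \ge\ (1-\vare)\,\frac12\|u_0\|_{L^2}^2 .
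\]
The dissipation rate has a positive limit at every instant. The field $u_0$ is a stationary circular flow, yet the weak limit of $u^\nu$ comes to rest at time $T$. The initial velocity can be taken exactly equal to $u_0$ if the forces are only required to vanish in $L^1((0,T);L^2)$. Our forces supply, in the limit, neither energy nor enstrophy of order $1/\nu$. They are not identically zero, however, and we do not settle the problem with $f^\nu\equiv0$.

The mechanism is as follows. Consider thin jets running along a closed material curve of length $\ell(t)$. Their enstrophy does not depend on $\ell$, their energy is proportional to $\ell^{-2}$, and their rate of viscous decay is proportional to $\ell^2$. A very long curve can thus carry enstrophy of order $1/\nu$ at a negligible cost in energy. If the curve shortens so quickly that $\int\ell^2dt$ stays bounded, this enstrophy survives, and the jets absorb energy from the surrounding flow and dissipate it. The difficulty is that the jets resist shortening, and no outside agent is available to overcome them. The fluid must do the work itself, starting from a velocity field which is compact in $L^2$. We arrange the curves so that this requirement becomes a scalar equation, elliptic in space and time, which we solve using convexity.

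Several ingredients have a history. The growth of a wave which is being unmixed is the mechanism of Orr \cite{Orr}. The reaction of small scales on large ones that we use is akin to the instability of Meshalkin and Sinai \cite{MS} and to Kraichnan's negative eddy viscosity \cite{Kraichnan}. Oscillations of finite amplitude in incompressible flow were studied in \cite{DM,Cheverry}. Incompressible flows which deform tubular neighborhoods of curves in a prescribed way appear in \cite{ACM}. Our reduced equation is of the type considered by Brezis \cite{Brezis}, with a coefficient that depends on the solution.

There are six more sections. Section 2 fixes the notation and the notion of approximation. Section 3 constructs jets along closed curves, and Section 4 assembles many such curves into a circular flow. Section 5 contains the {\it a priori} estimates for the reduced equation, and Section 6 solves it. In Section 7 we pass to the inviscid limit and discuss the result.

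\section{Preliminaries}

Let $\Omega\subset\R^2$ be a bounded domain with smooth boundary, and let $\alpha\in C^2(\partial\Omega)$, $\alpha\ge0$. We consider
\begin{equation}\label{NS}
\left\{\begin{array}{ll}
u_t+u\cdot\nabla u=-\nabla p+\nu\Delta u+f,\quad \mbox{div }u=0 & \mbox{in }\Omega\times(0,T),\\
u\cdot\nn=0,\quad 2(Du)_S\,\nn\cdot\tau+\alpha\,u\cdot\tau=0 & \mbox{on }\partial\Omega\times(0,T).
\end{array}\right.
\end{equation}
Here $(Du)_S$ is the symmetric part of the Jacobian matrix. On any simple closed curve, $\nn$ is the outward unit normal, $\tau=\nn^\perp$, and $\kappa$ is the curvature, positive for a circle. We write $x^\perp=(-x_2,x_1)$. By the usual energy argument, a weak solution in $C([0,T];L^2)\cap L^2((0,T);H^1)$ is determined by its initial value and its force; see \cite{CMR,Kelliher}.

Translating and rescaling space and time multiplies $\nu$ by a constant and does not affect our statements. We therefore assume that $T=1$ and that $\Omega$ contains $B=\{|x|<3\}$. We use polar coordinates $(r,\theta)$ and write $\Ann=\{1<r<2\}$. A field is {\it circular} if it has the form $g(r)e_\theta$. The norm of $L^2(\Omega)$ is denoted by $\|\cdot\|$.

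Let $\PP$ be the orthogonal projection of $L^2(\Omega)$ onto the divergence-free fields tangent to $\partial\Omega$. For vector-valued distributions we write $G\sim F$ if $G-F$ is the gradient of a function in $L^2(\Omega)$. If $G\sim F$ and $F\in L^2$, we set $\PP G=\PP F$. This does not depend on the choice of $F$, since $\PP$ annihilates gradients of $H^1$ functions.

We call a vector field {\it admissible} if it is smooth on $[0,1]\times\R^2$, divergence free, and compactly supported in $[0,1]\times B$. An admissible field $u$ satisfies the boundary conditions trivially. It is thus the solution of (\ref{NS}) with initial value $u(0)$ and with the smooth force
\[
N_\nu(u)=\PP\,(u_t+u\cdot\nabla u-\nu\Delta u).
\]

\begin{definition}
Let $v,F,E,D$ be functions of $t\in[0,1]$ with values in $H^{-1}(\Omega)$, $L^2(\Omega)$, $\R$ and $\R$, respectively. The quadruple $(v,F,E,D)$ is attainable if there are admissible fields $u^\nu$, $\nu>0$, such that, as $\nu\to0$ and uniformly in $t$,
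\[
u^\nu\to v\mbox{ in }H^{-1},\quad N_\nu(u^\nu)\to F\mbox{ in }L^2,\quad \|u^\nu\|^2\to E,\quad \nu\|\nabla u^\nu\|^2\to D.
\]
\end{definition}

Our goal is an attainable quadruple with $F=0$, $E(0)=\|v(0)\|^2$ and $D>0$. We reach it through several successive limits, using the following observation.

\begin{lemma}\label{closed}
A limit of attainable quadruples, in $H^{-1}\times L^2\times\R\times\R$ and uniformly in $t$, is attainable.
\end{lemma}

\begin{proof}
Choose $\nu_n\downarrow0$ so that the family associated with the $n$-th quadruple is within $1/n$ of it, in all four senses, for $\nu<\nu_n$. Use the $n$-th family when $\nu_{n+1}\le\nu<\nu_n$.
\end{proof}

\section{Approximating curves under compression}

We begin with an oscillating flow along a family of parallel material curves.

\begin{lemma}\label{wave}
Let $\mu>0$ and let $V$ be admissible. Let $\Phi$ be a smooth function on a relatively open set $\mathcal O\subset[0,1]\times B$ such that
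\[
\Phi_t+V\cdot\nabla\Phi=0,\qquad |\nabla\Phi|=\Lambda(t,\Phi),
\]
where $\Lambda=\Lambda(t,a)$ is smooth and positive. Let $b_0$ be a smooth function such that $b_0(\Phi)$ has compact support in $\mathcal O$, and set
\[
b(t,a)=b_0(a)\exp\Big(-\frac\mu2\int_0^t\Lambda(t',a)^2dt'\Big),\qquad k=\mathrm{div}\,\frac{\nabla\Phi}{|\nabla\Phi|}.
\]
Then, with $b$ and $\Lambda$ evaluated at $(t,\Phi)$, the following quadruple is attainable:
\[
\Big(V,\ \ \PP\big(V_t+V\cdot\nabla V-b^2\Lambda^{-3}k\nabla\Phi\big),\ \ \|V\|^2+\int b^2\Lambda^{-2}dx,\ \ \frac\mu2\int b^2dx\Big).
\]
\end{lemma}

\begin{proof}
Define $\lambda$ by $\nu=\mu\lambda^2/2$, and let $u^\nu=V+w$, where
\[
w=gZ,\qquad Z=\nabla^\perp\Phi,\qquad g=\sqrt2\,b\,\Lambda^{-2}\cos(\Phi/\lambda).
\]
Since $g$ is a function of $t$ and $\Phi$, the field $w$ is divergence free, and $u^\nu$ is admissible.

Write $D_t=\partial_t+V\cdot\nabla$. From $D_t\Phi=0$ and $\mbox{div }V=0$ we get $D_tZ=Z\cdot\nabla V$. Also $D_t|Z|=\Lambda_t$, the subscript denoting the derivative at fixed $a$. Hence
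\[
Z\cdot\nabla V=\frac{\Lambda_t}{\Lambda}Z+h\nabla\Phi
\]
for a smooth function $h$ independent of $\lambda$. As $D_tg=-(\frac\mu2\Lambda^2+2\Lambda_t/\Lambda)g$, we obtain
\[
D_tw+w\cdot\nabla V=(D_tg)Z+2g\,Z\cdot\nabla V=-\frac\mu2\Lambda^2w+2gh\nabla\Phi .
\]
On the other hand $\nu\Delta w=-\frac\mu2\Lambda^2w+O(\lambda)$. Finally, $g$ and $|Z|$ are constant on the level curves of $\Phi$, whose curvature is $k$. Therefore
\[
w\cdot\nabla w=-g^2\Lambda k\nabla\Phi=-b^2\Lambda^{-3}k\,\big(1+\cos(2\Phi/\lambda)\big)\nabla\Phi .
\]
For any smooth $h'$ compactly supported in $\mathcal O$, and $j=1,2$,
\[
h'\cos(j\Phi/\lambda)\nabla\Phi\ \sim\ -\frac\lambda j\sin(j\Phi/\lambda)\nabla h'=O(\lambda).
\]
This disposes of the two oscillating multiples of $\nabla\Phi$ above. Since $\nu\Delta V\to0$, the convergence of $N_\nu(u^\nu)$ follows.

For the other three limits, note that $w=\lambda\nabla^\perp(\sqrt2\,b\Lambda^{-2}\sin(\Phi/\lambda))+O(\lambda)$, and that
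\[
|w|^2=2b^2\Lambda^{-2}\cos^2(\Phi/\lambda),\qquad \nu|\nabla u^\nu|^2=\mu b^2\sin^2(\Phi/\lambda)+O(\lambda).
\]
Since $\nabla\Phi\ne0$, an integration by parts shows that the oscillating parts of these quantities, and $V\cdot w$, have integrals of order $\lambda$.
\end{proof}

The hypothesis on $|\nabla\Phi|$ is restrictive. We remove it by concentrating the oscillations near finitely many curves. Below, $\delta_\Gamma$ denotes arclength measure on $\Gamma$.

\begin{lemma}\label{curves}
Let $A,\mu>0$ and let $v$ be admissible. Let $\Gamma_1(t),\dots,\Gamma_m(t)$ be disjoint smooth simple closed curves in $B$, transported by $v$, all of length $\ell(t)$. Set
\[
\Sigma(t)=A\,\ell(t)^{-3}\exp\Big(-\mu\int_0^t\ell^2dt'\Big).
\]
Then the following quadruple is attainable:
\[
\Big(v,\ \ \PP\Big(v_t+v\cdot\nabla v-\Sigma\sum_j\kappa\,\nn\,\delta_{\Gamma_j}\Big),\ \ \|v\|^2+m\Sigma\ell,\ \ \frac\mu2m\Sigma\ell^3\Big).
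\]
\end{lemma}

\begin{proof}
Let $\Omega_j(t)$ be the region enclosed by $\Gamma_j(t)$. Its area is constant. Near $\Gamma_j(t)$ let $\rho$ be the signed distance to the curve, positive outside, and put
\[
\Phi=\ell\rho+\pi\rho^2 .
\]
For small $|a|$, the level set $\{\Phi=a\}$ consists of one curve parallel to each $\Gamma_j$. That curve has length $\ell+2\pi\rho$ and encloses the area $|\Omega_j|+a$. In particular $\Phi$ pushes Lebesgue measure forward to $m\,da$. Moreover
\[
|\nabla\Phi|=\ell+2\pi\rho=\Lambda(t,\Phi),\qquad \Lambda(t,a)=\sqrt{\ell(t)^2+4\pi a}.
\]

We first modify $v$ so that it transports $\Phi$ near the curves. Let $G=\Phi_t+v\cdot\nabla\Phi$, which vanishes on each $\Gamma_j$. On each closed level curve,
\[
\oint\frac{G}{\Lambda}\,ds=-\frac{d}{dt}(\mbox{enclosed area})+\oint v\cdot\nn\,ds=0 .
\]
Hence there is a smooth function $\chi$ near the curves with $\tau\cdot\nabla\chi=G/\Lambda$ and with mean zero on each closed level curve. It satisfies $\nabla^\perp\chi\cdot\nabla\Phi=-G$. It vanishes on the $\Gamma_j$, so $\chi=\Phi\chi_1$ with $\chi_1$ smooth.

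Fix $\zeta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and let $\zeta_1(y)=y\zeta(y)$. For small $d>0$ define $V=v+z$, where
\begin{equation}\label{z}
z=\nabla^\perp\big(\zeta(\Phi/d)\chi\big)=\zeta_1'(\Phi/d)\,\chi_1\nabla^\perp\Phi+d\,\zeta_1(\Phi/d)\,\nabla^\perp\chi_1 .
\end{equation}
The field $V$ is admissible, is bounded uniformly in $d$, and satisfies
\[
(\partial_t+V\cdot\nabla)\Phi=\big(1-\zeta(\Phi/d)\big)G .
\]
The right side vanishes for $|\Phi|\le d$ and is $O(d)$ for $|\Phi|\le2d$. Thus $(\partial_t+V\cdot\nabla)(\Phi/d)$ is bounded uniformly in $d$ on the support of $z$. By (\ref{z}), so is $(\partial_t+V\cdot\nabla)z$. Consequently
\[
V_t+V\cdot\nabla V-(v_t+v\cdot\nabla v)=z\cdot\nabla v+(\partial_t+V\cdot\nabla)z
\]
is uniformly bounded and supported in a set of area $O(d)$. Both this difference and $z$ tend to zero in $L^2$ as $d\to0$, uniformly in $t$.

Now apply Lemma \ref{wave} on $\mathcal O=\{|\Phi|<d\}$ with $b_0(a)=(A/d)^{1/2}\psi(a/d)$, where $\psi\in C_c^\infty(-1,1)$ and $\int\psi^2=1$. As $d\to0$, uniformly in $t$,
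\[
\int b^2\Lambda^{-2}dx=m\int b^2\Lambda^{-2}da\to m\Sigma\ell,\qquad \int b^2dx\to m\Sigma\ell^3 .
\]
Let $\Theta_j=\int_\Phi^d b^2\Lambda^{-3}da$ in the component of $\{|\Phi|<d\}$ containing $\Gamma_j$, extended by a constant on the inside and by zero on the outside. Then $\Theta_j\to\Sigma\one_{\Omega_j}$ in $L^2$, uniformly in $t$. Let $\tilde k$ be a smooth function on $[0,1]\times\overline\Omega$, independent of $d$, which agrees with $k$ near the curves. We have
\[
-b^2\Lambda^{-3}k\nabla\Phi=\sum_j\tilde k\,\nabla\Theta_j\ \sim\ -\sum_j\Theta_j\nabla\tilde k\ \longrightarrow\ -\Sigma\sum_j\one_{\Omega_j}\nabla\tilde k
\]
in $L^2$, uniformly in $t$. Since
\[
-\one_{\Omega_j}\nabla\tilde k\sim\tilde k\,\nabla\one_{\Omega_j}=-\kappa\,\nn\,\delta_{\Gamma_j},
\]
Lemma \ref{closed} completes the proof.
\end{proof}

{\bf Remark:} The curves act on the fluid like interfaces with surface tension $-\Sigma$. The quantity $\Sigma\ell/2$ is the energy hidden in each of them.

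\section{Approximating circular flows}

We now fill $\Ann$ with many curves of the form $\theta=\xi(t,r)+\mbox{const}$. Let $H=L^2((1,2),r^3dr)$, with inner product $\langle\cdot,\cdot\rangle$. For a function $\eta$ on $[1,2]$ define
\[
L(\eta)=\int_1^2\sqrt{1+r^2\eta_r^2}\,dr,\qquad M(\eta)=-r^{-3}\partial_r\big(r\,S(r\eta_r)\big),
\]
where $S(q)=q/\sqrt{1+q^2}$. Thus $L(\eta)\ge1$ is the length of the curve $\theta=\eta(r)$. It bounds the total variation of $\eta$.

\begin{Prop}\label{cells}
Let $A,\mu>0$ and let $\xi\in C^2([0,1]\times[1,2])$ satisfy $\xi_r=0$ at $r=1,2$. Write $L(t)=L(\xi(t))$, and set
\begin{equation}\label{law}
\sigma(t)=A\,L(t)^{-3}\exp\Big(-\mu\int_0^tL^2dt'\Big).
\end{equation}
Then $(v,F,E,D)$ is attainable, where
\begin{align*}
v&=r\xi_t\,\one_\Ann\,e_\theta, & F&=r\big(\xi_{tt}-\sigma M(\xi)\big)\one_\Ann\,e_\theta,\\
E&=2\pi\big(\|\xi_t\|_H^2+\sigma L\big), & D&=\pi\mu\,\sigma L^3 .
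\end{align*}
\end{Prop}

\begin{proof}
Note that $\PP F=F$. We may assume that $\xi$ is smooth and independent of $r$ near $r=1$ and near $r=2$. Indeed, choose smooth maps $\phi_n$ of $[1,2]$ into itself, constant near each endpoint and equal to the identity on $[1+1/n,2-1/n]$, with $|\phi_n-r|\le C/n$, $|\phi_n'|\le C$ and $|\phi_n''|\le Cn$. Since $\xi_r$ vanishes at the endpoints, the functions $\xi(t,\phi_n(r))$ are bounded in $C^2$, and they equal $\xi$ outside two strips of width $1/n$. Their quadruples therefore converge to that of $\xi$. We then approximate in $C^2$ by mollification and use Lemma \ref{closed}. Extend $\xi$ to $r<1$ and to $r>2$ as a function of $t$ alone.

\smallskip
{\it The curves.} Let $m$ be large, let $\delta>0$ be small depending on $m$, and put $\beta=\pi/m-\delta^2$. We construct a smooth closed convex curve containing the two segments $\{\theta=\pm\beta,\ 1\le r\le2\}$. Fix a smooth nondecreasing function $\zeta_0$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $\kappa_\pm>0$ let
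\[
\kappa_0(r)=\kappa_+\,\zeta_0\Big(\frac{r-2}{\delta}\Big)+\kappa_-\,\zeta_0\Big(\frac{1-r}{\delta}\Big).
\]
Continue the segment $\theta=\beta$ at both ends as the curve with curvature $\kappa_0(r)$, bending towards the axis $\theta=0$. After a length $O(\delta)$, the continuations are arcs of circles of radii $1/\kappa_\pm$.

As $\delta\to0$ these circles converge, locally uniformly in $\kappa_\pm$, to circles tangent to the ray $\theta=\pi/m$ at $r=2$ and at $r=1$. The centers of the limit circles cross the axis when $1/\kappa_+=2\tan(\pi/m)$ and $1/\kappa_-=\tan(\pi/m)$, respectively. For small $\delta$, the intermediate value theorem thus gives $\kappa_\pm$, close to these values, for which both centers lie on the axis. Follow each arc until it meets the axis. It does so orthogonally, and $r$ is monotone along the way. Then reflect in the axis.

The resulting curve $\Gamma$ is smooth and convex. It lies in the set
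\[
\{|\theta|\le\beta,\ \ 1-C/m\le r\le2+C/m\},
\]
and its two caps have total length at most $C/m$, with $C$ an absolute constant. For $j=1,\dots,m$, let $\Gamma_j(t)$ be the image of $\Gamma$ under
\[
(r,\theta)\mapsto\big(r,\ \theta+\xi(t,r)+2\pi j/m\big).
\]
These curves are disjoint. The caps move rigidly, so the common length is $\ell=2L+O(1/m)$. The curves are transported by the admissible field $v_m=\zeta_m(r)\,r\xi_t\,e_\theta$, where $0\le\zeta_m\le1$ is a cutoff equal to $1$ on $[1-C/m,2+C/m]$ and supported in $[1-2C/m,2+2C/m]$.

Apply Lemma \ref{curves} with $8\pi A/m$ and $\mu/4$ in place of $A$ and $\mu$. Then $m\Sigma\to\pi\sigma$ uniformly as $m\to\infty$. The first, third and fourth entries of the quadruple converge to $v$, $E$ and $D$. Since $v_m\cdot\nabla v_m$ is a gradient,
\[
\partial_tv_m+v_m\cdot\nabla v_m\ \sim\ \zeta_m\,r\xi_{tt}\,e_\theta\ \longrightarrow\ r\xi_{tt}\one_\Ann e_\theta\quad\mbox{in }L^2 .
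\]
It remains to examine $-\Sigma\sum_j\kappa\,\nn\,\delta_{\Gamma_j}$, which we split between the sides and the caps.

\smallskip
{\it The sides.} The $2m$ sides are level curves of $\vartheta=\theta-\xi(t,r)$. With $q=r\xi_r$,
\[
\frac{\nabla\vartheta}{|\nabla\vartheta|}=\frac{e_\theta-qe_r}{\sqrt{1+q^2}},\qquad k:=\mbox{div }\frac{\nabla\vartheta}{|\nabla\vartheta|}=r^2M(\xi).
\]
The function $k$ is smooth, independent of $m$, and compactly supported in $\Ann$. On each side $\kappa\,\nn=k\nabla\vartheta/|\nabla\vartheta|$, whatever the orientation. Hence the sides contribute $-\Sigma k\nabla(J(\vartheta))$, where $J$ is a step function with unit upward jumps at the points $\pm\beta+2\pi j/m$. We can normalize it so that $J(\vartheta)=m\vartheta/\pi+J_0(\vartheta)$, with $J_0$ periodic and $|J_0|\le2$.

We have $k\nabla\vartheta=(k/r)e_\theta-k\xi_re_r$, and the last term is a gradient. Therefore
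\[
-\Sigma k\nabla(J(\vartheta))\ \sim\ -\frac{m\Sigma}{\pi}\,rM(\xi)\,e_\theta+\Sigma J_0(\vartheta)\nabla k .
\]
Since $\Sigma=O(1/m)$, the right side converges uniformly to $-\sigma rM(\xi)\one_\Ann e_\theta$.

\smallskip
{\it The caps.} Let $W(t)$ be the part of $\Omega$ outside all the curves. The caps contribute
\[
-\Sigma\,\kappa_0(r)\nabla\one_W\ \sim\ \Sigma\,\kappa_0'(r)\,\one_W\,e_r .
\]
For fixed $m$, the function $\kappa_0'$ is $O(1/\delta)$ and is supported in two annuli of width $\delta$. In these annuli $\Gamma$ is within $O(\delta^2)$ of the rays $\theta=\pm\pi/m$, so $W$ occupies an area $O(\delta^3)$ of them. The $L^2$ norm of the last expression is thus $O(\delta^{1/2})$. We choose $\delta$ so that it is less than $1/m$.

All these limits are uniform in $t$. Letting $m\to\infty$ and using Lemma \ref{closed}, we obtain the result.
\end{proof}

\section{{\it A priori} estimates for the reduced problem}

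The force in Proposition \ref{cells} vanishes when $\xi_{tt}=\sigma M(\xi)$. This equation is elliptic in $(t,r)$. Accordingly, we prescribe the initial shape of the curves and the final velocity:
\begin{equation}\label{red}
\left\{\begin{array}{ll}
\xi_{tt}=\sigma(t)M(\xi) & \mbox{in }(0,1)\times(1,2),\\
\xi_r=0 & \mbox{at }r=1,2,\\
\xi(0)=\xi_0,\quad \xi_t(1)=0. &
\end{array}\right.
\end{equation}
The initial velocity $\xi_t(0)$ is part of the solution. In this section $\sigma$ is a given positive Lipschitz function, and $\xi_0\in C_c^\infty(1,2)$.

The functional $L$ is convex and $M$ is its gradient in $H$. More precisely, if $\eta_0\in C^2[1,2]$ and $\eta_0'$ vanishes at the endpoints, then
\begin{equation}\label{subgrad}
L(\eta)\ge L(\eta_0)+\langle M(\eta_0),\eta-\eta_0\rangle\qquad\mbox{for all }\eta\in C^1[1,2].
\end{equation}
We will apply the following lemma to three different convex functionals.

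\begin{lemma}\label{convex}
Let $\xi\in C^2([0,1]\times[1,2])$ with $\xi_t(1)=0$, and let $\mathcal G$ be a continuous functional on $C^1[1,2]$. Suppose that for each $t\in[0,1]$ there is $y(t)\in H$ such that
\[
\mathcal G(\eta)\ge\mathcal G(\xi(t))+\langle y(t),\eta-\xi(t)\rangle\ \mbox{ for all }\eta,\qquad \langle y(t),\xi_{tt}(t)\rangle\ge h(t),
\]
where $h\ge0$ is continuous. Then $g(t)=\mathcal G(\xi(t))$ is convex and nonincreasing, and $g(0)-g(1)\ge\int_0^1t\,h(t)\,dt$.
\end{lemma}

\begin{proof}
Taking $\eta=\xi(t\pm d)$ gives
\[
\liminf_{d\to0}\frac{g(t+d)+g(t-d)-2g(t)}{d^2}\ge h(t).
\]
Let $g_1(t)=\int_t^1(t'-t)h(t')\,dt'$. By Schwarz's criterion, the continuous function $g-g_1$ is convex. The hypothesis at $t=1$ gives $g(t)\ge g(1)-O((1-t)^2)$, so the left derivative of $g-g_1$ at $t=1$ is nonpositive. Hence $g-g_1$ is nonincreasing. Since $g_1$ is convex and nonincreasing, all the assertions follow.
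\end{proof}

\begin{lemma}\label{exist}
Problem (\ref{red}) has a unique solution in $C^2([0,1]\times[1,2])$ satisfying $|r\xi_r|\le q_0:=\max|r\xi_0'|$. It is bounded in $C^{2,\gamma}$, where $\gamma>0$ and the bound depend only on $\xi_0$, $\min\sigma$ and the Lipschitz norm of $\sigma$.
\end{lemma}

\begin{proof}
Replace $S$ by a smooth odd function $\tilde S$ which agrees with it on $[-q_0,q_0]$ and satisfies $0<c\le\tilde S'\le1$. Extend $\sigma$ evenly about $t=1$. Extend $\xi_0$ and the function $r$ evenly about $r=1$ and $r=2$, to $2$-periodic functions of a variable $x$, and call the latter extension $\bar r$. On the cylinder $[0,2]\times(\R/2\mathbb Z)$ consider
\[
\partial_t(\bar r^3\xi_t)+\partial_x\big(\sigma\,\bar r\,\tilde S(\bar r\xi_x)\big)=0,\qquad \xi=\xi_0\ \mbox{ at }t=0,2 .
\]
This is the Euler-Lagrange equation of a uniformly convex functional of quadratic growth. It has a unique weak solution, which inherits the reflection symmetries and is bounded by $\max|\xi_0|$.

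The equation is uniformly elliptic, with Lipschitz dependence on $(t,x)$. By the standard regularity theory, the solution lies in $H^2\cap C^{1,\gamma}$ up to the boundary; see \cite[Chapter 4]{LU} and \cite[Theorem 1]{Lieberman}. With $q=\bar r\xi_x$ it satisfies
\[
\bar r^3\xi_{tt}+\sigma\bar r^2\tilde S'(q)\,\xi_{xx}=-\sigma\,\bar r'\big(\tilde S(q)+q\tilde S'(q)\big).
\]
By symmetry $q$ vanishes on the lines where $\bar r'$ jumps, so the right side is H\"older continuous. Schauder's estimates now give the $C^{2,\gamma}$ bound. By symmetry, $\xi$ satisfies the boundary conditions in (\ref{red}).

To bound $q$, let $\Psi(q)=(|q|-q_0)_+^3$ and $\mathcal G(\eta)=\int_1^2\Psi(r\eta_r)\,dr/r$. The first hypothesis of Lemma \ref{convex} holds with $y=-r^{-3}\partial_r(\Psi'(q))$. Put $G(q)=\int_0^q\Psi''\tilde S$, which is nonnegative. Since $q=0$ at the endpoints,
\begin{align*}
\sigma^{-1}\langle y,\xi_{tt}\rangle&=\int_1^2r^{-3}\,\partial_r(\Psi'(q))\,\partial_r(r\tilde S(q))\,dr\\
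&=\int_1^2\Big(r^{-2}\Psi''(q)\tilde S'(q)\,q_r^2+3r^{-4}G(q)\Big)dr\ \ge\ 0 .
\end{align*}
Hence $\mathcal G(\xi(t))\le\mathcal G(\xi_0)=0$. Thus $|q|\le q_0$ and $\xi$ solves (\ref{red}). Any $C^2$ solution with $|q|\le q_0$ extends to a weak solution on the cylinder, which gives uniqueness.
\end{proof}

The next lemma contains the two estimates on which the construction depends. Part (b) says that the curves shorten quickly. Part (c) will give compactness of the initial velocities.

\begin{lemma}\label{apriori}
Let $\xi$ be the solution in Lemma \ref{exist}, and let $L(t)=L(\xi(t))$.

{\rm(a)} $L(t)$ is convex and nonincreasing, $L'=\langle M(\xi),\xi_t\rangle$, and $\frac{d}{dt}\|\xi_t\|_H^2=2\sigma L'$.

{\rm(b)} If $\eta\in C^1[1,2]$ and $L(\eta)\le K$, then
\[
\int_0^1t\,\sigma(t)\,(L(t)-K)_+\,dt\le\frac12\|\xi_0-\eta\|_H^2 .
\]

{\rm(c)} For $0<t\le1$,
\[
\Big\|\xi_t(0)-\frac{\xi(t)-\xi_0}{t}\Big\|_H^2\le2\big(\|\xi_t(0)\|_H^2-\|\xi_t(t)\|_H^2\big).
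\]
\end{lemma}

\begin{proof}
For (a), apply Lemma \ref{convex} to $\mathcal G=L$, with $y=M(\xi)$ and $h=0$. The two identities follow by differentiation and integration by parts.

For (b), let $\mathcal C$ be the closure in $H$ of the convex set $\{\eta\in C^1:L(\eta)\le K\}$, and let $\Pi$ be the nearest-point projection onto $\mathcal C$. The functional $\mathcal G=\frac12\mathrm{dist}(\cdot,\mathcal C)^2$ is convex, and its gradient at $\xi$ is $y=\xi-\Pi\xi$. By (\ref{subgrad}) and density,
\[
\langle M(\xi),\xi-\eta\rangle\ge L(\xi)-K\qquad\mbox{for every }\eta\in\mathcal C .
\]
Also $y=0$ when $L(\xi)\le K$. Hence $\langle y,\xi_{tt}\rangle\ge\sigma(L-K)_+$, and Lemma \ref{convex} gives (b).

For (c), fix $t$ and let $g(t')=\langle\xi(t)-\xi(t'),\xi_t(t')\rangle$ for $0\le t'\le t$. By (a), both $L$ and $\|\xi_t\|_H$ are nonincreasing. Using (\ref{subgrad}),
\[
g'(t')\le-\|\xi_t(t')\|_H^2+\sigma(t')\big(L(t)-L(t')\big)\le-\|\xi_t(t)\|_H^2 .
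\]
Since $g(t)=0$, the average $\overline U=(\xi(t)-\xi_0)/t$ satisfies $\langle\overline U,\xi_t(0)\rangle\ge\|\xi_t(t)\|_H^2$. It also satisfies $\|\overline U\|_H\le\|\xi_t(0)\|_H$. Expanding $\|\xi_t(0)-\overline U\|_H^2$ gives (c).
\end{proof}

\section{Solvability of the reduced problem}

We now couple (\ref{red}) with the law (\ref{law}), and let the initial length tend to infinity. Fix a nonzero $\phi\in C_c^\infty(0,1)$ and define
\[
\xi_0^N(r)=\sum_{n=1}^N\phi\big(2^n(r-1)-1\big),\qquad \xi_0^0=0 .
\]
The terms have disjoint supports in $(1,2)$. With constants depending only on $\phi$,
\begin{equation}\label{data}
cN\le L(\xi_0^N)\le1+CN,\qquad \|\xi_0^N-\xi_0^n\|_H^2\le C2^{-n}\quad(n\le N).
\end{equation}
The sequence converges in $H$ to a function $\xi_0^\infty$ of unbounded variation.

\begin{Prop}\label{reduced}
Let $\mu>0$. There are constants $A,C_1\ge1$ and, for each $N\ge1$, a $C^2$ solution $\xi^N$ of (\ref{red}), (\ref{law}) with $\xi^N(0)=\xi_0^N$, such that
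\[
L(\xi^N(t))\le C_1t^{-1/3},\qquad \|\xi_t^N(t)\|_H^2\le A .
\]
The sequence of initial velocities $\xi_t^N(0)$ is relatively compact in $H$.
\end{Prop}

\begin{proof}
Fix $N$. Let $\sigma$ be any positive Lipschitz function with $\sigma(t)\ge t$, and let $\xi$ be the solution given by Lemma \ref{exist} with datum $\xi_0^N$. By (\ref{data}), for every $K\ge1$ there is $n\le N$ such that $L(\xi_0^n)\le K$ and
\[
\|\xi_0^N-\xi_0^n\|_H^2\le Ce^{-cK}\le CK^{-8}.
\]
Since $L$ is nonincreasing, Lemma \ref{apriori}(b) gives $t^3(L(t)-K)\le CK^{-8}$. Taking $K=t^{-1/3}$ we find
\begin{equation}\label{length}
L(t)\le C_1t^{-1/3},\qquad \int_0^1L^2dt\le3C_1^2,
\end{equation}
with $C_1\ge1$ depending only on $\phi$. We choose
\[
A=C_1^3\exp(3\mu C_1^2).
\]

Write $L_0=L(\xi_0^N)$. Let $\mathcal S$ be the set of functions $\sigma$ on $[0,1]$ with
\[
\max(t,L_0^{-3})\le\sigma(t)\le A
\]
and with Lipschitz constant at most
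\[
C_N=A\big(3\|M(\xi_0^N)\|_H\sqrt{2AL_0}+\mu L_0^2\big).
\]
It is a nonempty, convex and compact subset of $C[0,1]$. For $\sigma\in\mathcal S$, let $\hat\sigma$ be the right side of (\ref{law}), computed from the corresponding solution $\xi$.

By (\ref{length}) and the choice of $A$, we have $C_1^3L^{-3}\le\hat\sigma\le A$. Hence $\max(t,L_0^{-3})\le\hat\sigma\le A$. By Lemma \ref{apriori}(a),
\[
\|\xi_t(0)\|_H^2=-2\int_0^1\sigma L'dt\le2AL_0,\qquad |L'(t)|\le|L'(0)|\le\|M(\xi_0^N)\|_H\|\xi_t(0)\|_H .
\]
As $|\hat\sigma'|\le A(3|L'|+\mu L_0^2)$, we conclude that $\hat\sigma\in\mathcal S$. The map $\sigma\mapsto\hat\sigma$ is continuous on $\mathcal S$, by the uniqueness and the uniform $C^{2,\gamma}$ bound in Lemma \ref{exist}. Schauder's theorem gives a fixed point, and we call the corresponding solution $\xi^N$.

Write $L_N(t)=L(\xi^N(t))$. Since now $\sigma\le AL_N^{-3}$, Lemma \ref{apriori}(a) yields
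\begin{equation}\label{drop}
\|\xi^N_t(0)\|_H^2-\|\xi^N_t(t)\|_H^2\le-2A\int_0^tL_N^{-3}L_N'\,dt'\le A\,L_N(t)^{-2}.
\end{equation}
Taking $t=1$ gives $\|\xi_t^N(0)\|_H^2\le A$. The same bound holds at later times by monotonicity.

It remains to prove compactness. Let $K\ge1$. The functions of total variation at most $K$ form a closed subset of $H$ which does not contain $\xi_0^\infty$. Moreover
\[
\|\xi^N(t)-\xi_0^\infty\|_H\le\sqrt A\,t+\|\xi_0^N-\xi_0^\infty\|_H .
\]
Hence there is a time $t\in(0,1]$, independent of $N$, such that $L_N(t)>K$ for all large $N$. For these $N$, Lemma \ref{apriori}(c) and (\ref{drop}) give
\[
\Big\|\xi_t^N(0)-\frac{\xi^N(t)-\xi_0^N}{t}\Big\|_H\le\frac{\sqrt{2A}}{K}.
\]
At this fixed time the functions $\xi^N(t)$ are bounded in $H$ and, by (\ref{length}), in total variation. They are therefore relatively compact in $H$. Since $\xi_0^N$ converges, the difference quotients above are relatively compact as well. As $K$ is arbitrary, the sequence $\xi_t^N(0)$ is totally bounded.
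\end{proof}

\section{Inviscid limit and Conclusions}

\begin{Theorem}\label{main}
Let $\Omega\subset\R^2$ be a bounded domain with smooth boundary, and let $\alpha\in C^2(\partial\Omega)$, $\alpha\ge0$. Let $T>0$ and $\vare\in(0,1)$. There exist a nonzero, compactly supported circular field $u_0\in L^2(\Omega)$ and, for each $\nu>0$, a smooth solution $u^\nu$ of (\ref{NS}) with a smooth force $f^\nu$, such that the following hold as $\nu\to0$.

{\rm(i)} $u^\nu(0)\to u_0$ strongly in $L^2(\Omega)$, and $f^\nu\to0$ strongly in $L^\infty((0,T);L^2(\Omega))$.

{\rm(ii)} $\nu\|\nabla u^\nu(t)\|^2$ converges uniformly on $[0,T]$ to a continuous, strictly positive function $D(t)$, and
\[
\int_0^TD(t)\,dt\ge(1-\vare)\,\frac12\|u_0\|^2 .
\]

{\rm(iii)} For every $t\in[0,T]$, $u^\nu(t)$ converges weakly in $L^2(\Omega)$ to a circular field $u(t)$. One has $u(T)=0$, and $u$ is not a weak solution of the Euler equations with initial velocity $u_0$.
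\end{Theorem}

\begin{proof}
Normalize as in Section 2, and take $\mu=1/\vare$. Apply Proposition \ref{cells} to the solutions $\xi^N$ of Proposition \ref{reduced}, and write $\sigma_N$ for the corresponding coefficients. We obtain attainable quadruples $(v_N,0,E_N,D_N)$, with
\[
D_N(t)=\pi\mu A\exp\Big(-\mu\int_0^tL_N^2\,dt'\Big).
\]
By (\ref{length}) these functions are equicontinuous, and $\pi\mu C_1^3\le D_N\le\pi\mu A$. They are also nonincreasing. By (\ref{law}), $(\sigma_NL_N)'=-2\sigma_NL_N'-\mu\sigma_NL_N^3$. Together with Lemma \ref{apriori}(a), this gives the energy balance
\begin{equation}\label{balance}
E_N(t)=E_N(0)-2\int_0^tD_N\,dt',\qquad E_N(0)=\|v_N(0)\|^2+2\pi A\,L_N(0)^{-2}.
\end{equation}

The velocities $\xi_t^N$ are bounded in $H$. They are weakly equicontinuous in time, since for $\eta\in C^1[1,2]$
\[
|\langle\xi^N_{tt},\eta\rangle|=\sigma_N\Big|\int_1^2r\,S(r\xi^N_r)\,\eta_r\,dr\Big|\le2A\int_1^2|\eta_r|\,dr .
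\]
Along a subsequence, $v_N$ therefore converges in $C([0,1];H^{-1})$ to a weakly continuous family $u(t)\in L^2$ of circular fields supported in $\overline\Ann$, with $u(1)=0$. By Proposition \ref{reduced} we may also assume that $v_N(0)\to u_0:=u(0)$ strongly in $L^2$. Finally we may assume that $D_N\to D$ uniformly.

Since $L_N(0)\to\infty$, it follows from (\ref{balance}) that $E_N$ converges uniformly to
\[
E(t)=\|u_0\|^2-2\int_0^tD\,dt' .
\]
By Lemma \ref{closed}, the quadruple $(u,0,E,D)$ is attainable. Let $u^\nu$ be a family which attains it, and let $f^\nu=N_\nu(u^\nu)$.

Then $f^\nu\to0$ in $L^\infty((0,1);L^2)$, and $u^\nu(t)\rightharpoonup u(t)$ in $L^2$ for each $t$. At $t=0$ we also have $\|u^\nu(0)\|^2\to E(0)=\|u_0\|^2$, so the convergence is strong. This proves (i).

We have $D\ge\pi\mu C_1^3>0$. Since $E(1)\ge0$, this shows that $u_0\neq0$. Using $\xi_t^N(1)=0$ and $L_N\ge1$,
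\[
E_N(1)=2\pi\sigma_N(1)L_N(1)\le\frac2\mu D_N(1)\le\frac2\mu\int_0^1D_N\,dt\le\vare E_N(0).
\]
Hence $E(1)\le\vare\|u_0\|^2$, which is the inequality in (ii).

If $\varphi$ is a circular test field, then $u\cdot(u\cdot\nabla)\varphi=0$ pointwise. A weakly continuous circular weak solution of the Euler equations is therefore stationary. As $u(0)\ne0$ and $u(1)=0$, we obtain (iii).
\end{proof}

The dependence of the initial velocity on $\nu$ can be transferred to the force.

\begin{Cor}\label{fixed}
With $u_0$ as in Theorem \ref{main}, there are forces $\tilde f^\nu\to0$ in $L^1((0,T);L^2(\Omega))$ such that the weak solutions $\tilde u^\nu$ of (\ref{NS}) with these forces and with $\tilde u^\nu(0)=u_0$ satisfy
\[
\liminf_{\nu\to0}\ \nu\int_0^T\|\nabla\tilde u^\nu\|^2dt\ge(1-\vare)\,\frac12\|u_0\|^2 .
\]
\end{Cor}

\begin{proof}
Fix $\nu$. Let $z=\chi\,e^{\nu t\Delta}u_0$, where $e^{\nu t\Delta}$ is the heat flow in the plane and $\chi\in C_c^\infty(B)$ is radial and equal to $1$ for $r\le5/2$. The field $z$ is circular and belongs to $C([0,1];L^2)\cap L^2((0,1);H^1)$. Moreover $N_\nu(z)$ is bounded in $L^2$, and $\|z(t)\|_{L^\infty}\le C_\nu t^{-1/2}$.

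Let $\zeta(t)$ increase smoothly from $0$ on $[0,\delta/2]$ to $1$ on $[\delta,1]$. Put $y=u^\nu-z$, $\tilde u^\nu=z+\zeta y$ and
\[
\tilde f^\nu=N_\nu(\tilde u^\nu)=(1-\zeta)N_\nu(z)+\zeta f^\nu+\zeta'y-\zeta(1-\zeta)\,\PP(y\cdot\nabla y).
\]
The last term has norm at most $C_\nu\|\nabla y\|_{L^2((0,\delta)\times\Omega)}$ in $L^1((0,1);L^2)$. Therefore
\[
\limsup_{\delta\to0}\|\tilde f^\nu\|_{L^1((0,1);L^2)}\le\|f^\nu\|_{L^1((0,1);L^2)}+\|u^\nu(0)-u_0\| .
\]
Since $\tilde u^\nu=u^\nu$ for $t\ge\delta$, it suffices to choose $\delta=\delta(\nu)\le\nu$ small enough.
\end{proof}

{\bf Remark 1:} The forces in Theorem \ref{main} are not the source of the dissipated energy, since their work tends to zero. Nor are they the source of the enstrophy. For an admissible solution with vorticity $\omega$, the enstrophy identity and Young's inequality give
\[
\nu\|\omega(t)\|^2\le\nu\|\omega(0)\|^2+\frac12\int_0^t\|f\|^2dt' .
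\]
Thus the enstrophy of order $1/\nu$ is already present at $t=0$, in a part of the flow whose energy tends to zero. The forces are negligible even in comparison with the viscous term, because $\|\nu\Delta u^\nu\|\ge\nu\|\nabla u^\nu\|^2/\|u^\nu\|$ stays bounded away from zero.

{\bf Remark 2:} The velocities vanish near $\partial\Omega$, so the friction coefficient plays no part in the construction. It may depend on $\nu$ in any way. The same proof, with the appropriate projection $\PP$, applies to the no-slip condition, to the torus and to the plane. In each case, strong convergence of the data in $L^2$ and of the forces in $L^\infty((0,T);L^2)$ is not enough to exclude anomalous dissipation.

\medskip
Three questions remain. The first is whether the forces can be removed altogether. The jets we use should be unstable, with growth rates that diverge as $\nu\to0$, so we do not expect the unforced solution with the same initial velocity to follow ours. One would have to correct the initial velocity instead, perhaps by solving a two-point problem in time, as we did for the reduced equation. The second is whether a single initial velocity and a single force, both independent of $\nu$, can produce anomalous dissipation. The third is the question of critical regularity raised in \cite{LNP}, which now has an answer on each side. Bounds on the initial vorticity in $L^p$, $p>1$, prevent the loss of energy, while compactness of the initial velocity in $L^2$ does not when vanishing forces are allowed. We have not tried to optimize the regularity of $u_0$, and we do not know the exact threshold.

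\end{document}
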